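# Uniform convergence and confidence bands for empirical optimal transport maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The supremum norm error of the empirical optimal transport map is determined, up to the boundary, for smooth positive densities on smooth convex domains of $\mathbb R^d$. Its order is $(\log n/n)^{1/d}$ when $d\ge3$. When $d=2$ it is $\log n/\sqrt n$, and the limiting constant is computed. The upper bounds come from an exponential inequality of Dvoretzky–Kiefer–Wolfowitz type. Further applications are finite-sample confidence bands for multivariate quantile functions, which have optimal width when $d\ge3$, and uniform bounds for optimal matchings. The proofs linearise the transport problem in weak norms and return to the supremum norm through a Liouville theorem.

*AMS subject classifications.* Primary 62G20; secondary 62G15, 49Q22.

*Keywords.* Brenier map, multivariate quantiles, supremum norm, weak norms, random matching.

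## 1. Introduction

Let $Y_1,\dots,Y_n$ be independent draws from a law $Q$ on $\mathbb R^d$, with empirical measure $Q_n$, and let $P$ be a known reference law with a density. There is a unique gradient of a convex function $T$ that pushes $P$ to $Q$, and a unique one $T_n$ that pushes $P$ to $Q_n$ [7]. These optimal transport maps serve as multivariate quantile functions, and their inverses as ranks [14, 25].

When $d=1$ and $P$ is uniform they are the usual quantile functions. If $Q$ has a density bounded below on its supporting interval, the Dvoretzky–Kiefer–Wolfowitz inequality gives

$$
\Pr(\|T_n-T\|_\infty>t)\le 2\exp(-cnt^2).
$$

This fixes the uniform rate of convergence and underlies simultaneous inference on quantiles.

For $d\ge2$ uniform consistency is known [14, 21, 25], but the correct uniform rate has, to our knowledge, remained open. The $L^2$-error is of order $n^{-1/d}$, with an extra factor $\sqrt{\log n}$ in the plane [29]. Monotonicity converts this into a uniform bound at the price of the exponent $2/(d+2)$; see [2, 6] and the local rates in [21]. The result is about $n^{-2/(d(d+2))}$, which is polynomially slower than the $L^2$-rate. The obstacle is that $T_n$ is piecewise constant, so the Monge–Ampère equation cannot be linearised around $T$ in any norm that sees $\nabla T_n$.

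Castillo and Nickl [11] met an obstacle of the same kind for nonparametric posteriors, and we use their remedy. One first measures the error in a norm weak enough for it to be asymptotically linear. One then recovers a strong norm from regularity that the objects possess in advance. Here the first step shows that averages of $T_n-T$ over balls of radius $r$ are linear in $Q_n-Q$, up to an error $m^2/r$, where $m=\|T_n-T\|_\infty$. The available regularity is convexity of the potential, by which $T_n-T$ is within $Cr$ of these averages. Since $Cr+m^2/r\ge cm$ for every $r$, plain interpolation gives nothing. The additional ingredient is a rigidity theorem that replaces $Cr$ by $\varepsilon r$.

Under the standard smoothness condition stated below, we prove that in probability

$$
\|T_n-T\|_\infty\asymp\Big(\frac{\log n}{n}\Big)^{1/d}\quad(d\ge3),\qquad
\frac{\sqrt n}{\log n}\,\|T_n-T\|_\infty\to\Gamma\quad(d=2),
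$$

with $\Gamma$ explicit. The underlying theorem is deterministic and holds for arbitrary target measures. It therefore also shows that a confidence ball for $Q$ in a weak multiscale norm is mapped to a confidence band for $T$, of optimal width when $d\ge3$.

The closest earlier work is the large-scale regularity theory of Goldman, Huesmann and Otto [23], which makes rigorous the linearisation proposed in [10] and first used for the matching cost in [3]. Their estimates are interior and concern Lebesgue measure as reference. For uniform data on the flat torus they hold above a random radius with stretched exponential moments [22]. A union bound then gives the uniform rate $n^{-1/d}$ up to a power of $\log n$ in that homogeneous case without boundary. We treat variable densities and boundaries, and we identify the power of the logarithm and the planar constant.

González-Sanz, Mordant and Sheng [24] and Kono [26] have recently obtained limit theorems for empirical potentials and for scalar functionals, and the fluctuations of the cost on the torus are determined in [18, 19]. Those results concern integrated quantities. Confidence bands for transport maps on the line are given in [30]. Our compactness argument is modelled on [4, 15], and the idea of combining a multiscale test with a regularity or shape constraint appears in [12, 16].

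The rest of this section fixes the setting and the weak norms. Section 2 states the statistical results. Section 3 proves the deterministic theorem on which they rest, and Section 4 contains the remaining proofs.

### 1.1. Empirical transport maps

Throughout, $d\ge2$ and $\Omega,\Lambda\subset\mathbb R^d$ are bounded open convex sets with $C^\infty$ boundaries. The laws $P$ and $Q$ have strictly positive densities $p\in C^\infty(\bar\Omega)$ and $q\in C^\infty(\bar\Lambda)$. For a probability measure $\nu$ on $\bar\Lambda$, let $T_\nu=\nabla\varphi_\nu$ be the optimal map from $P$ to $\nu$. It is evaluated at the points of $\Omega$ where the convex function $\varphi_\nu$ is differentiable. We write

$$
T=T_Q,\qquad T_n=T_{Q_n},\qquad m(\nu)=\|T_\nu-T\|_{L^\infty(\Omega)}.
$$

**Condition 1.** The map $T$ extends to a $C^\infty$ diffeomorphism of $\bar\Omega$ onto $\bar\Lambda$.

This holds automatically if both domains are uniformly convex [8, 32], and trivially if $P=Q$. It is assumed from now on. The matrix $H=\nabla T$ is then symmetric and uniformly positive definite, and $\det H=p/(q\circ T)$.

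Constants $c,C>0$ may depend on $P,Q$ and may change from line to line. We write $\sigma h=\int h\,d\sigma$, and "whp" means with probability tending to one. A number is *dyadic* if it equals $2^{-j}$ for an integer $j\ge0$, and dyadic cubes are half-open. Finally,

$$
\delta(x)=\operatorname{dist}(x,\partial\Omega),\qquad
\ell_n=\Big(\frac{\log n}{n}\Big)^{1/d},\qquad
\lambda(t)=\begin{cases}\log(2/t),&d=2,\\1,&d\ge3.\end{cases}
$$

### 1.2. Weak norms and the linearised problem

For a signed measure $\sigma$ on $\bar\Lambda$ and $0<r\le1$, put

$$
\omega_r(\sigma)=r^{-d-1}\sup_h|\sigma h|,
$$

where $h$ ranges over 1-Lipschitz functions on $\mathbb R^d$ that vanish outside some ball of radius $r$. Such an $h$ is bounded by $r$. Replacing it by a constant on each dyadic cube $S$ of side $\ell\le r$ gives

$$
\omega_r(\nu-Q)\le C\Big(\frac\ell r+\ell^{-d}\max_S|(\nu-Q)(S)|\Big).\tag{1}
$$

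The linearised Monge–Ampère operator is $-\operatorname{div}(A\nabla\,\cdot)$, where $A=pH^{-1}$, with the conormal boundary condition. Its Neumann function $G(z,z')$ satisfies, for $f\in C^1(\bar\Omega)$ with average $\bar f$ and with derivatives taken in $z'$,

$$
\int_\Omega A\nabla G(z,\cdot)\cdot\nabla f=f(z)-\bar f,\qquad
|\nabla^kG(z,z')|\le C|z-z'|^{2-d-k},\quad k=1,2.\tag{2}
$$

These are the classical estimates for smooth coefficients on a smooth domain [27].

Fix a random vector $Z$ with a density in $C_c^\infty(\Omega)$. For $x\in\bar\Omega$ and $0<r\le1$, let $\eta_{x,r}$ be the density of $(1-r)x+rZ$. By convexity it has compact support in $\Omega\cap B(x,Cr)$. Define the vector-valued functions

$$
\zeta_{x,r}(z)=\int\nabla G(z,z')\,\eta_{x,r}(z')\,dz',\qquad g_{x,r}=\zeta_{x,r}\circ T^{-1}.
$$

The $i$th component of $\zeta_{x,r}$ is the smooth mean-zero solution of

$$
\int_\Omega A\nabla\zeta^{(i)}\cdot\nabla f=\int_\Omega\eta_{x,r}\,\partial_if\qquad\text{for all }f\in H^1(\Omega).\tag{3}
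$$

Moreover,

$$
|\nabla^kg_{x,r}(y)|\le C(r+|y-Tx|)^{1-d-k},\qquad y\in\bar\Lambda,\ k=0,1,2.\tag{4}
$$

For $k=0$ this follows from (2). For $k=1,2$, apply the Schauder estimates for (3) on the rescaled set $\Omega\cap B(z,c(r+|z-x|))$. The right-hand side of the equation vanishes there unless $|z-x|\le Cr$.

Let $\mathcal N_r$ be a maximal $r$-separated subset of $\bar\Omega$, so that $\#\mathcal N_r\le Cr^{-d}$. The linear prediction for the displacement, and the weak seminorm at scale $r$, are

$$
L_r\sigma(x)=\sigma g_{x,r},\qquad
\|\sigma\|_r=\omega_r(\sigma)+r^{-1}\max_{x\in\mathcal N_r}|L_r\sigma(x)|.
$$

## 2. Uniform inference for transport maps

### 2.1. An exponential inequality

**Theorem 1.** *For all $n\ge1$ and $0<t\le1$,*

$$
\Pr(\|T_n-T\|_\infty>t)\le Ct^{-d}\exp\Big(-\frac{cnt^d}{\lambda(t)}\Big).
$$

If the ball $B(y,t)\subset\Lambda$ contains no observation, then $\|T_n-T\|_\infty\ge t$. For small $t$ this has probability at least $\exp(-Cnt^d)$, so the exponent is of the right order when $d\ge3$.

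**Corollary 1.** *If $d\ge3$, then $c\ell_n\le\|T_n-T\|_\infty\le C\ell_n$ whp.*

The upper bounds pass to the empirical rank map. If $x$ maximises $x\cdot y-\varphi_{Q_n}(x)$ over $\bar\Omega$, then Lemma 1(a) below gives $|x-T^{-1}y|\le C\|T_n-T\|_\infty$, uniformly in $y\in\bar\Lambda$.

### 2.2. The exact constant in the plane

For $d=2$ the uniform error is governed by the maximum of a logarithmically correlated field. For a unit vector $v$ set

$$
s^2(x,v)=\frac{v\cdot H(x)v}{4\pi\sqrt{p(x)\,q(Tx)}},\qquad
\Gamma=\max_{x\in\bar\Omega,\ |v|=1}s(x,v).
$$

**Theorem 2.** *If $d=2$, then $\dfrac{\sqrt n}{\log n}\|T_n-T\|_\infty\to\Gamma$ in probability.*

For example, $\Gamma=1/2$ when $P=Q$ is uniform on the unit disc.

The bottleneck distance $W_\infty(Q_n,Q)$ has order $\ell_n$ for $d\ge3$ and order $(\log n)^{3/4}/\sqrt n$ for $d=2$ [20, 28, 31]. Thus, when $P=Q$, the longest displacement of the quadratic optimiser is within a constant of the best possible in dimensions three and higher. In the plane it is larger by a factor of order $(\log n)^{1/4}$.

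### 2.3. Confidence bands

Suppose $\Lambda$ is known, and fix $0<\alpha<1$. Consider the dyadic cubes $S$ that meet $\bar\Lambda$ and have side $\ell(S)\in[\ell_n/2,1]$. With $c_S$ the centre of $S$, define

$$
h_{S,0}=1_S,\qquad h_{S,i}(y)=\frac{(y-c_S)_i}{\ell(S)}\,1_S(y),\quad1\le i\le d.
$$

Let $N_n\le Cn$ be the number of these functions, and put $\tau=\log(2N_n/\alpha)$. With $\nu$ ranging over all probability measures on $\bar\Lambda$, set

$$
\mathcal C_n=\Big\{T_\nu:\ |(\nu-Q_n)h_{S,i}|\le\sqrt{2\tau\nu(S)/n}+\tau/n\ \text{ for all }S,i\Big\}.
$$

This set contains $T_n$ and involves no smoothness parameter. Write $|\mathcal C_n|_\infty$ for its diameter in the supremum norm, and $\Pr_\nu$ for sampling from $\nu$.

**Theorem 3.** *Let $n\ge2$, and let constants depend also on $\alpha$.*

(a) *For every probability measure $\nu$ on $\bar\Lambda$, $\Pr_\nu(T_\nu\in\mathcal C_n)\ge1-\alpha$.*

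(b) *With $\Pr_Q$-probability at least $1-1/n$, $|\mathcal C_n|_\infty\le C\ell_n\lambda(\ell_n)$.*

(c) *Any confidence sets $\mathcal C_n'$ with property* (a) *satisfy*

$$
\liminf_n\Pr\nolimits_Q(|\mathcal C_n'|_\infty\ge c\ell_n)\ge1-2\alpha.
$$

So for $d\ge3$ and $\alpha<1/2$ the band has the smallest order of width that any distribution-free band can have. For $d=2$ its width is at most $(\log n)^{3/2}/\sqrt n$ in order, and we do not claim that this is optimal.

### 2.4. Discrete sources and matchings

Multivariate ranks are often computed by matching the sample to a grid [25]. The next result allows both marginals to be perturbed.

**Theorem 4.** *Let $\mu,\nu$ be probability measures on $\bar\Omega,\bar\Lambda$ with $0<W:=W_\infty(\mu,P)+W_\infty(\nu,Q)\le1$. Every coupling $\pi$ of $\mu$ and $\nu$ that is optimal for the quadratic cost satisfies*

$$
\sup_{(x,y)\in\operatorname{supp}\pi}|y-Tx|\le CW\log(2/W).
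$$

By Theorem 2, the factor $\log(2/W)$ cannot be replaced by a constant in general. For $d\ge3$, matching a sample from $Q$ to a sample from $P$, or to a grid within $W_\infty$-distance $C\ell_n$ of $P$, gives uniform error $O_P(\ell_n\log n)$. We do not know whether the last logarithm is needed for such random data.

## 3. From weak norms to the supremum norm

The results of this section are deterministic, and $\nu$ is any probability measure on $\bar\Lambda$.

### 3.1. Linearisation in weak norms

**Theorem 5.** *There is $C_1\ge1$ such that, whenever $m(\nu)\le r\le1$ and $x\in\bar\Omega$,*

$$
\Big|\int(T_\nu-T)\,\eta_{x,r}-L_r(\nu-Q)(x)\Big|\le\frac{C_1m(\nu)^2}{r}.
$$

*Proof.* Let $g$ be a component of $g_{x,r}$ and $\zeta=g\circ T$. Then $A\nabla\zeta=p\,\nabla g(T)$. Taking $f=\varphi_\nu-\varphi_Q$ in (3) shows that the corresponding component of $\int(T_\nu-T)\eta_{x,r}$ equals

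$$
\int\nabla g(T)\cdot(T_\nu-T)\,dP=(\nu-Q)g-\int\big[g(T_\nu)-g(T)-\nabla g(T)\cdot(T_\nu-T)\big]dP.
$$

The segment from $Tz$ to $T_\nu z$ lies in $\bar\Lambda$ and has length at most $m(\nu)\le r$. By (4), the bracket at $z$ is at most $Cm(\nu)^2(r+|z-x|)^{-d-1}$ in absolute value. Integration gives the claim. ∎

### 3.2. Rigidity at the scale of the displacement

We begin with two consequences of monotonicity.

**Lemma 1.** (a) *If $(x,y)\in\bar\Omega\times\bar\Lambda$ and $(y-T_\nu z)\cdot(x-z)\ge0$ for almost every $z\in\Omega$, then $|y-Tx|\le Cm(\nu)$.*

(b) *If $\nu_j\to Q$ weakly, then $m(\nu_j)\to0$.*

*Proof.* (a) The hypothesis gives $(Tz-y)\cdot(x-z)\le m(\nu)|x-z|$. By continuity this holds for all $z\in\bar\Omega$. Write $y=Tx'$ and take $z=(x+x')/2$. The left side is at least $c|x-x'|^2$, so $|x-x'|\le Cm(\nu)$.

(b) Choose $x_j$ with $|T_{\nu_j}x_j-Tx_j|\ge m(\nu_j)/2$. Every subsequence has a further subsequence along which $(x_j,T_{\nu_j}x_j)\to(x,y)$ and $T_{\nu_j}\to T$ almost everywhere [33, Corollary 5.23]. Then $(x,y)$ satisfies the hypothesis of (a) with $\nu=Q$, and hence $y=Tx$. ∎

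The next theorem says that the displacement is nearly constant on any scale where it is bounded and the target looks like $Q$.

**Theorem 6.** *For all $D,\varepsilon>0$ there is $\kappa\in(0,1)$ with the following property. If $m(\nu)\le r\le\kappa$ and $\omega_r(\nu-Q)\le\kappa$, then*

$$
|(T_\nu-T)(x)-(T_\nu-T)(x')|\le\varepsilon r\qquad\text{whenever }|x-x'|\le Dr.
$$

*Proof.* Suppose not. Then there are $r_j\to0$ and $\nu_j$, with $m(\nu_j)\le r_j$ and $\omega_{r_j}(\nu_j-Q)\to0$, and points $x_j,x_j'$ that violate the conclusion. We pass to subsequences without further mention. Let $x_j\to x_0$ and $H_0=H(x_0)$. On $\Omega_j=(\Omega-x_j)/r_j$ define

$$
\phi_j(z)=\frac{\varphi_{\nu_j}(x_j+r_jz)-\varphi_{\nu_j}(x_j)-r_jT(x_j)\cdot z}{r_j^2},\qquad
T^j(z)=\frac{T(x_j+r_jz)-T(x_j)}{r_j}.
$$

The maps $T^j$ are uniformly bi-Lipschitz, $T^j(z)-H_0z\to0$ uniformly on bounded sets, and $|\nabla\phi_j-T^j|\le1$. The domains $\Omega_j$ converge to a set $U$, which is $\mathbb R^d$ or an open half-space. By convexity, $\phi_j\to\phi$ locally uniformly in $U$ and $\nabla\phi_j\to\nabla\phi$ almost everywhere. Here $\phi$ is convex and $|\nabla\phi(z)-H_0z|\le1$.

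*The limit preserves volume.* For $h\in C_c^1(\mathbb R^d)$,

$$
\int_{\Omega_j}\big[h(\nabla\phi_j)-h(T^j)\big]\,p(x_j+r_jz)\,dz
=r_j^{-d}\int h\Big(\frac{y-Tx_j}{r_j}\Big)\,d(\nu_j-Q)(y).
$$

By a partition of unity, the right side is at most $C_h\omega_{r_j}(\nu_j-Q)$ in absolute value. The integrands on the left are supported in a fixed ball. Hence

$$
\int_Uh(\nabla\phi(z))\,dz=\int_Uh(H_0z)\,dz.
$$

Therefore $\psi(z)=\phi(H_0^{-1/2}z)$ is convex on $V=H_0^{1/2}U$. Its gradient maps $V$ into $\bar V$, preserves Lebesgue measure on $V$, and is at bounded distance from the identity.

*The limit is a translation.* If $V$ is a half-space, a rigid motion applied to both source and target lets us assume $V=\{z_d>0\}$. Since $\partial_d\psi\ge0$, the even extension of $\psi$ is convex on $\mathbb R^d$. Its gradient still preserves Lebesgue measure and has bounded displacement. So in both cases we may work on $\mathbb R^d$.

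The slopes that belong to the subdifferential of $\psi$ at two distinct points form a null set, and so does their preimage under $\nabla\psi$. Thus, for every Borel set $E$,

$$
|\partial\psi(E)|=|(\nabla\psi)^{-1}(\partial\psi(E))|=|E|.
$$

By the Jörgens–Calabi–Pogorelov theorem, (F1) in Section 4.1, $\psi$ is quadratic. Bounded displacement forces $\nabla\psi$ to be a translation. In the original coordinates this reads

$$
\nabla\phi(z)=H_0(z+b)\ \text{ on }U,\qquad U+b=U.
$$

*Convergence holds up to the boundary.* Let $z_j\in\Omega_j$ be points of differentiability of $\phi_j$ with $z_j\to z\in\bar U$. Since $\nabla\phi_j(z_j)\in T^j(\bar\Omega_j)$, any limit of this bounded sequence has the form $H_0w$ with $w\in\bar U$. Monotonicity of $\nabla\phi_j$ gives

$$
H_0(w-z'-b)\cdot(z-z')\ge0
$$

for almost every $z'\in U$, and hence for every $z'\in\bar U$. The choice $z'=(z+w-b)/2\in\bar U$ yields $w=z+b$.

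It follows that $\nabla\phi_j(z_j)-T^j(z_j)\to H_0b$ for every such sequence. Taking $z_j=0$ and $z_j=(x_j'-x_j)/r_j$ contradicts the choice of $x_j,x_j'$. ∎

### 3.3. The comparison theorem

**Theorem 7.** *For every $\varepsilon\in(0,1)$ there are $K\ge1$ and $\kappa\in(0,1)$ with the following property. Suppose that*

$$
Km(\nu)\le r\le2Km(\nu),\qquad 0<r\le\kappa,\qquad \omega_r(\nu-Q)\le\kappa.
$$

*Then, for all $x\in\bar\Omega$ and almost all $z\in\Omega$ with $|z-x|\le r$,*

$$
|T_\nu z-Tz-L_r(\nu-Q)(x)|\le\varepsilon m(\nu).
$$

*In particular, $(1-\varepsilon)m(\nu)\le\max_{x\in\mathcal N_r}|L_r(\nu-Q)(x)|$.*

*Proof.* Take $K=2C_1/\varepsilon$, so that the error in Theorem 5 is at most $\varepsilon m(\nu)/2$. The support of $\eta_{x,r}$ lies within $Dr$ of $z$, where $D=1+\operatorname{diam}\Omega$. Apply Theorem 6 with this $D$ and with $\varepsilon/(4K)$ in place of $\varepsilon$. It shows that $T_\nu z-Tz$ differs from $\int(T_\nu-T)\eta_{x,r}$ by at most $\varepsilon r/(4K)\le\varepsilon m(\nu)/2$. ∎

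**Corollary 2.** *There are $c_0,C_0>0$ such that for every $\nu\ne Q$ some dyadic $r$ satisfies*

$$
m(\nu)/C_0\le r\le C_0m(\nu)\qquad\text{and}\qquad\|\nu-Q\|_r\ge c_0.
$$

*Proof.* Take $K,\kappa$ from Theorem 7 with $\varepsilon=1/2$. If $2Km(\nu)\le\kappa$, choose a dyadic $r\in[Km(\nu),2Km(\nu)]$. Then either $\omega_r(\nu-Q)>\kappa$, or

$$
\max_{\mathcal N_r}|L_r(\nu-Q)|\ge m(\nu)/2\ge r/(4K).
$$

If $2Km(\nu)>\kappa$, take $r=1$ and note that $m(\nu)\le\operatorname{diam}\Lambda$. Convergence in $\omega_1$ implies weak convergence, so Lemma 1(b) bounds $\omega_1(\nu-Q)$ away from zero on this set of measures. ∎

## 4. Remaining proofs

**Proof of Theorem 1.** Fix a dyadic $r$ and $\kappa>0$. Use (1) with $\ell/r$ a small dyadic number depending on $\kappa$. There are $O(\ell^{-d})$ cubes, each of $Q$-measure at most $C\ell^d$. Bernstein's inequality (F2) gives

$$
\Pr(\omega_r(Q_n-Q)\ge\kappa)\le C_\kappa r^{-d}\exp(-c_\kappa nr^d).\tag{5}
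$$

By (4), $\|g_{x,r}\|_\infty\le Cr^{1-d}$ and $Q|g_{x,r}|^2\le Cr^{2-d}\lambda(r)$. Apply (F2) to each component of $g_{x,r}$, $x\in\mathcal N_r$, with $\tau=cnr^d/\lambda(r)$ and $c$ small. Together with (5) this yields

$$
\Pr(\|Q_n-Q\|_r\ge c_0)\le Cr^{-d}\exp(-cnr^d/\lambda(r)).
$$

By Corollary 2 it remains to sum over dyadic $r\ge t/C_0$. The function $r^d/\lambda(r)$ is increasing, and the sum of the factors $r^{-d}$ is at most $Ct^{-d}$. ∎

**Proof of Corollary 1.** The upper bound follows from Theorem 1. For the lower bound, choose $N\ge cn/\log n$ disjoint balls $B_j\subset\Lambda$ of radius $c\ell_n$, with $a_j=Q(B_j)\le\log n/(2n)$. Put

$$
Z_j=(1-a_j)^{-n}1\{Q_n(B_j)=0\}.
$$

Then $EZ_j=1$, $EZ_jZ_k\le1$ for $j\ne k$, and $EZ_j^2\le n^{2/3}$ for large $n$. Hence

$$
N^{-1}\sum_jZ_j\to1\quad\text{in }L^2.\tag{6}
$$

In particular, whp one of the balls is empty. ∎

Theorem 2 needs the variance of $g_{x,r}$ scale by scale. Note that $Q(v\cdot g_{x,r})^2=P(v\cdot\zeta_{x,r})^2$.

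**Lemma 2.** *Let $d=2$ and $\theta>0$. There is $M$ such that, for $x\in\bar\Omega$, $|v|=1$ and $Mr\le\rho\le1/M$, the integral*

$$
I=\int_{\rho<|z-x|\le2\rho}(v\cdot\zeta_{x,r}(z))^2\,dP(z)
$$

*satisfies*

(a) *$|I-s^2(x,v)\log2|\le\theta$ if $\delta(x)\ge M\rho$;*

(b) *$I\le2s^2(x,v)\log2+\theta$ if $\delta(x)\le\rho/M$.*

*Proof.* It suffices to consider sequences along which $M\to\infty$, $x\to x_0$, $v$ converges and $(\Omega-x)/\rho\to U$. In case (a), $U=\mathbb R^2$. In case (b), $U$ is a half-plane with $0\in\partial U$.

Fix $w\in U\setminus\{0\}$. By (2), the fields $w'\mapsto\rho\nabla G(x+\rho w,x+\rho w')$ are bounded by $C/|w-w'|$ and are locally equi-Lipschitz away from $w$. Any limit is a gradient $\nabla G_0$ that tends to zero at infinity and satisfies

$$
\int_UA(x_0)\nabla G_0\cdot\nabla f=f(w),\qquad f\in C_c^\infty(\mathbb R^2).
$$

By Liouville's theorem, after a reflection in case (b), $G_0$ is the Neumann function of $U$ with pole $w$ for the constant matrix $A(x_0)$. Since $r/\rho\to0$, we obtain $\rho\,\zeta_{x,r}(x+\rho w)\to\nabla G_0(0)$, boundedly on $1<|w|\le2$.

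In case (a), with $H$ and $p$ evaluated at $x_0$,

$$
\nabla G_0(0)=\frac{\sqrt{\det H}}{2\pi p}\,\frac{Hw}{w\cdot Hw}.
$$

The square of $v\cdot\nabla G_0(0)$ is homogeneous of degree $-2$ in $w$. Substituting $H^{1/2}w$ as the new variable gives

$$
I\to\frac{\sqrt{\det H}\;v\cdot Hv}{4\pi p}\,\log2=s^2(x_0,v)\log2.
$$

In case (b), use the method of images in the new variable. It doubles the tangential component of $H^{1/2}v$ and removes the normal component, while the integral runs over half the annulus. So the limit is at most twice the preceding one. ∎

**Proof of Theorem 2.** For the values of $r$ used below, $\mathcal L:=\log(1/r)\sim\frac12\log n$. By (4), each dyadic annulus around $x$, and the ball $B(x,r)$, contributes $O(1)$ to $P|\zeta_{x,r}|^2$. We also need the following comparison: if $r\le\rho\le1$ and $|x-\bar x|\le\rho$, then

$$
\big\|\zeta_{\bar x,\rho}-\zeta_{x,r}1\{|\cdot-x|>\rho\}\big\|_{L^2(P)}\le C.\tag{7}
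$$

Indeed, on $B(x,C\rho)$ both terms are $O(1/\rho)$. Outside this ball their difference is at most $C\rho|z-x|^{-2}$, by (2) with $k=2$.

*Upper bound.* By Theorem 1, $m(Q_n)\le C\log n/\sqrt n$ whp. Suppose also that $m(Q_n)\ge\Gamma\log n/\sqrt n$. Then a dyadic $r$ as in Theorem 7 belongs to a deterministic set of $O(1)$ values, all of order $\log n/\sqrt n$. For these, (5) verifies the hypothesis on $\omega_r$ whp. After discretising the unit circle, it is enough to prove, for a fixed unit vector $v$ and a deterministic dyadic $r\asymp\log n/\sqrt n$, that whp

$$
\sqrt n\max_{x\in\mathcal N_r}(Q_n-Q)(v\cdot g_{x,r})\le(2\Gamma+o(1))\mathcal L.\tag{8}
$$

Variances are larger near the boundary, so a single union bound does not suffice. Assign to each $x\in\mathcal N_r$ the least dyadic $\rho\ge\max(r,\min(\delta(x),1))$. This divides $\mathcal N_r$ into $O(\mathcal L)$ layers. Fix one, and write $\rho=r^a$ with $0\le a\le1$. The layer has $O(\rho/r^2)$ points and a $\rho$-net of $O(1/\rho)$ points. For $x$ in the layer let $\bar x$ be a nearest net point, and put

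$$
h_1=v\cdot g_{\bar x,\rho},\qquad h_2=2v\cdot g_{x,r}-h_1.
$$

For any fixed $\theta$, Lemma 2(a) applies to all but $O(1)$ of the annuli around $x$ with radii between $r$ and $\rho$. Lemma 2(b) applies to all but $O(1)$ of those with larger radii. Hence, by (7), uniformly in $x$,

$$
Qh_1^2\le2a\Gamma^2\mathcal L+o(\mathcal L),\qquad
Qh_2^2\le\{4(1-a)+2a\}\Gamma^2\mathcal L+o(\mathcal L).
$$

The logarithms of the numbers of functions $h_1$ and $h_2$ are at most $a\mathcal L+O(1)$ and $(2-a)\mathcal L+O(1)$. Apply (F2), with $\tau$ equal to these logarithms plus $\sqrt{\mathcal L}$. All the functions are bounded by $C/r$, so the second term in (F2) is $O(n^{-1/2})$. Outside an event of probability $C\mathcal L\exp(-\sqrt{\mathcal L})$ we obtain, in all layers at once,

$$
\sqrt n(Q_n-Q)h_1\le(2a\Gamma+o(1))\mathcal L,\qquad
\sqrt n(Q_n-Q)h_2\le(2(2-a)\Gamma+o(1))\mathcal L.
$$

Since $v\cdot g_{x,r}=(h_1+h_2)/2$, this proves (8).

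*Lower bound.* Fix $0<s_0<\Gamma$. Choose a unit vector $v$ and a closed square $S_0\subset\Omega$ on which $s(\cdot,v)\ge s_0$. Take $r=(\log n)^5/\sqrt n$ and put $h_x=v\cdot g_{x,r}$. Theorems 1 and 5 give, whp,

$$
m(Q_n)\ge\max_{x\in S_0}(Q_n-Q)h_x-o(n^{-1/2}).\tag{9}
$$

Fix a large even integer $b$. Divide $S_0$ into $b^2$ equal squares, and keep the $(b/2)^2$ that lie in odd rows and odd columns. Repeat inside each retained square, for $J=\lfloor\mathcal L/\log b\rfloor$ generations in all. Let $\mathcal X$ be the set of centres of the final squares, so that $\#\mathcal X\le r^{-2}$.

Suppose distinct $x,x'\in\mathcal X$ have their last common ancestor in generation $k$. Then $R=|x-x'|\ge cb^{-k-1}$. On $B(x,R/2)$ the function $\zeta_{x',r}$ has bounded $L^2$-norm by (4), and likewise with $x,x'$ exchanged. Also $Qh_x=O(1)$. Applying Lemma 2(a) on these two disjoint balls gives, uniformly in $x,x'$,

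$$
\operatorname{Var}_Q(h_x-h_{x'})\ge2s_0^2(J-k)\log b-o(\mathcal L).\tag{10}
$$

Let $(\mathbb G_x)_{x\in\mathcal X}$ be centred Gaussian with the covariance of $(h_x(Y_1))_{x\in\mathcal X}$. Add independent $N(0,\theta\mathcal L)$ variables to its coordinates. This raises the expected maximum by at most $2\sqrt\theta\,\mathcal L$. By (10), for large $n$ the resulting increment variances dominate those of the branching random walk on the tree of squares with $N(0,s_0^2\log b)$ steps. So (F3), with $\theta\downarrow0$, yields

$$
\liminf_n\ \mathcal L^{-1}E\max_{\mathcal X}\mathbb G_x\ge2s_0\sqrt{\frac{\log(b/2)}{\log b}}.
$$

The maximum has variance $O(\mathcal L)$, so the same lower bound holds in probability.

Finally, the variables $(h_x(Y_i)-Qh_x)/\sqrt{\mathcal L}$ have variances bounded above and below, and are bounded by $B=C/r$. Since $B^2(\log n)^7/n\to0$, (F4) transfers the lower bound to $\sqrt n\max_{\mathcal X}(Q_n-Q)h_x$. Insert this in (9), and let $b\to\infty$ and $s_0\uparrow\Gamma$. ∎

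**Proof of Theorem 3.** Part (a) is (F2) with a union bound, because $|h_{S,i}|\le1_S$.

For (b), set $\beta(\ell)=\ell^d(\ell_n/\ell)^{d/2}$. For $\ell\ge\ell_n/2$ we have $\tau/n\le C\beta(\ell)\le C\ell^d$. By (F2), with probability at least $1-1/n$,

$$
|(Q_n-Q)h_{S,i}|\le C\beta(\ell(S))\qquad\text{for all }S,i.
$$

Work on this event and let $T_\nu\in\mathcal C_n$. The constraint with $i=0$ gives $\nu(S)\le C\ell(S)^d$, and then

$$
|(\nu-Q)h_{S,i}|\le C\beta(\ell(S))\qquad\text{for all }S,i.\tag{11}
$$

Let $r\ge\ell_n$ be dyadic. Using (1) with $\ell\asymp\sqrt{r\ell_n}$, we obtain

$$
\omega_r(\nu-Q)\le C(\ell_n/r)^{1/2}.\tag{12}
$$

Next let $g$ be a component of $g_{x,r}$. For dyadic $\ell$, define $g_\ell$ on each cube $S$ of side $\ell$ that meets $\bar\Lambda$, as follows. If $\ell>r$ and $\operatorname{dist}(S,Tx)\le\ell$, let $g_\ell=0$ on $S$. Otherwise let it be the first-order Taylor polynomial of $g$ at a point of $S\cap\bar\Lambda$. Put $g_2=0$.

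On $S$, the difference $g_\ell-g_{2\ell}$ is a linear combination of the $h_{S,i}$ with coefficients at most

$$
C\ell^2\big(\max(\ell,r)+\operatorname{dist}(S,Tx)\big)^{-d-1}.
$$

If $g_{2\ell}$ is a Taylor polynomial on $S$, so is $g_\ell$, and this follows from (4) with $k=2$. In the other case $2\ell>r$ and $\operatorname{dist}(S,Tx)\le C\ell$, and it follows from (4) with $k=0,1$. Summing over $S$ and using (11),

$$
|(\nu-Q)(g_\ell-g_{2\ell})|\le\frac{C\ell^2}{\max(\ell,r)}\Big(\frac{\ell_n}{\ell}\Big)^{d/2}.
$$

The terms with $\ell_n/2\le\ell\le r$ sum to at most $C\ell_n$. Those with $\ell>r$ sum to at most $C\ell_n\lambda(\ell_n)$. At the finest level $\ell_*\in[\ell_n/2,\ell_n)$, Taylor's formula gives $(\nu+Q)|g-g_{\ell_*}|\le C\ell_n^2/r\le C\ell_n$. With (12) we conclude that

$$
\|\nu-Q\|_r\le C(\ell_n/r)^{1/2}+C\ell_n\lambda(\ell_n)/r.
$$

The radius in Corollary 2 is therefore at most $C\ell_n\lambda(\ell_n)$, and so is $m(\nu)$. This proves (b).

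For (c), take the balls $B_j$ from the proof of Corollary 1, and let $Q^j$ be $Q$ conditioned on the complement of $B_j$. Then $m(Q^j)\ge c\ell_n$, and $Z_j$ is the likelihood ratio of $\Pr_{Q^j}$ with respect to $\Pr_Q$. By (6),

$$
\Pr\nolimits_Q(T_{Q^j}\in\mathcal C_n'\text{ for some }j)\ge\frac1N\sum_j\Pr\nolimits_{Q^j}(T_{Q^j}\in\mathcal C_n')-o(1)\ge1-\alpha-o(1).
$$

Since also $\Pr_Q(T\in\mathcal C_n')\ge1-\alpha$, the claim follows. ∎

**Proof of Theorem 4.** By Rockafellar's theorem, $\operatorname{supp}\pi$ lies in the subdifferential of a convex function $\phi$ on $\mathbb R^d$ whose subgradients are in $\bar\Lambda$. Let $\nu'$ be the image of $P$ under $\nabla\phi$, and put $m=m(\nu')$. Lemma 1(a) gives $|y-Tx|\le Cm$ on $\operatorname{supp}\pi$. So it suffices to bound $m$, and we may assume $m\ge W$.

Construct $(X,Y)\sim\pi$, $X'\sim P$ and $Y'\sim Q$ with $|X-X'|\le W$ and $|Y-Y'|\le W$. Put $Y''=\nabla\phi(X')$, which has law $\nu'$. All three of $Y,Y',Y''$ lie within $Cm$ of $TX'$. We claim that, for every ball $B$ of radius $m$,

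$$
E\big[|Y''-Y'|\,1\{X'\in B\}\big]\le CWm^d.\tag{13}
$$

Replacing $Y'$ by $Y$ costs at most $CWm^d$. The event $\{X'\in B,\ \delta(X')\le2W\}$ has probability at most $CWm^{d-1}$, so it contributes at most $CWm^d$. If $\delta(X')>2W$, then (F5) gives

$$
|Y''-Y|\le CW^{1-d}\Delta\phi(B(X',2W)).
$$

By Fubini's theorem this part contributes at most $CW\Delta\phi(3B\cap\Omega)$. On the convex set $3B\cap\Omega$ the oscillation of $\nabla\phi$ is at most $Cm$. The divergence theorem therefore gives $\Delta\phi(3B\cap\Omega)\le Cm^d$, and (13) follows.

Take $r\asymp m$ from Corollary 2 applied to $\nu'$. For Lipschitz $h$ we have $(\nu'-Q)h=E[h(Y'')-h(Y')]$. Cover $\Omega$ by balls of radius $m$ with bounded overlap and apply (13) to each. This gives $\omega_r(\nu'-Q)\le CW/r$, and, by (4) with $k=1$,

$$
|L_r(\nu'-Q)(x)|\le CW\int_\Omega(r+|z-x|)^{-d}\,dz\le CW\log(2/r).
$$

Hence $c_0r\le CW\log(2/r)$. As $r\ge W/C_0$, we obtain $m\le CW\log(2/W)$. ∎

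### 4.1. Some facts used in the proofs

**(F1)** A convex function $\psi:\mathbb R^d\to\mathbb R$ with $|\partial\psi(E)|=|E|$ for every Borel set $E$ is a quadratic polynomial. For this form of the Jörgens–Calabi–Pogorelov theorem see [9].

**(F2)** Bernstein's inequality: if $|h|\le b$ and $\nu h^2\le V$, then for $\tau>0$ the empirical measure $\nu_n$ of a sample from $\nu$ satisfies

$$
\Pr\big(|(\nu_n-\nu)h|>\sqrt{2V\tau/n}+b\tau/n\big)\le2e^{-\tau}.
$$

**(F3)** The expected maximum of a centred Gaussian vector is monotone in the variances of its increments (Sudakov–Fernique). The variance of the maximum is at most a constant times the largest coordinate variance. See [1, Chapter 2]. On the $k$-ary tree of depth $J$ with independent $N(0,\sigma^2)$ edge variables, the expected maximum of the sums from root to leaf is $(1+o(1))J\sigma\sqrt{2\log k}$ as $J\to\infty$ [5].

**(F4)** Let $\xi_1,\dots,\xi_n$ be i.i.d. centred vectors in $\mathbb R^k$, $3\le k\le n$, whose coordinates have variances in $[c,C]$ and are bounded by $B\ge1$. The distribution function of $\max_jn^{-1/2}\sum_i\xi_{ij}$ differs from that of the maximum of the Gaussian vector with the same covariance by at most $C'(B^2(\log n)^7/n)^{1/6}$, where $C'$ depends only on $c,C$ [13, Proposition 2.1].

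**(F5)** For convex $\phi$, with $\Delta\phi$ its distributional Laplacian,

$$
\operatorname{diam}\partial\phi(\bar B(x,t))\le C_dt^{1-d}\Delta\phi(B(x,2t)).
$$

This follows from the interior gradient bound for convex functions [17, Section 6.3] and the Poincaré inequalities for $\phi$ and $\nabla\phi$.
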